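# Continuous first integrals of typical Hamiltonian systems are in involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** KAM theory and examples of Herman show that smooth Hamiltonian systems can have non-trivial continuous first integrals robustly. We prove that, for a typical Hamiltonian on a closed symplectic manifold of dimension $2n$, all continuous first integrals are in involution. The Hamiltonian may be autonomous or time-periodic, and finitely smooth, $C^\infty$ or analytic. It follows that at most $n$ Lipschitz integrals are independent, and that all continuous integrals are constant on one non-displaceable invariant set. On aspherical manifolds, finitely many continuous integrals cannot confine the motion to sets of dimension less than $n$ on any open set.

The proof perturbs the system by an approximation of one of its own integrals. The effect of this perturbation is controlled in Hofer's metric, which requires no information about the dynamics.

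## 1. Introduction

Poincaré [Poi] showed that a general analytic family of perturbations of an integrable system has no first integral, other than the energy, that depends analytically on the parameter. Fermi [Fe] tried to deduce from a result of this kind that typical systems have dense orbits. Such a deduction requires excluding integrals of low regularity as well, and these do exist. A Cantor family of KAM circles of an area-preserving map produces a non-constant continuous integral, and the family survives perturbations. Herman found persistent families of invariant hypersurfaces in higher dimensions too (see [Yo]).

For $C^1$-generic symplectic maps the difficulty disappears, since they are transitive [ABC]. In the smooth category the integrals cannot all be removed, and one is led to the following question.

> *How many independent continuous first integrals can a typical smooth Hamiltonian system have? Can they confine its motion more tightly than in a completely integrable system?*

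We show that the continuous integrals of a typical system commute, as in Liouville's theory. This gives a negative answer to the second question, in the forms stated below.

### 1.1. Statement of the result

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with an auxiliary Riemannian metric. Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\phi_H^t$ be the flow of $H$ from time $0$ to time $t$. We treat two cases at once.

* In the *periodic case*, $H$ is a function on $\mathcal M=M\times\mathbb T$, and the set of times is $\mathbb J=\mathbb Z$.
* In the *autonomous case*, $H$ is a function on $\mathcal M=M$, and $\mathbb J=\mathbb R$.

An *orbit* is a set $\{\phi_H^t(x):t\in\mathbb J\}$. The *drift* of $F\in C(M)$ is
$$
\Delta_H(F)=\sup_{x\in M,\ t\in\mathbb J}|F(\phi_H^t x)-F(x)|.
$$
A *first integral* is a continuous function with zero drift.

Let $\mathcal X$ be a Fréchet space that is continuously embedded in $C^2(\mathcal M)$ and dense in $C(\mathcal M)$. Examples are $C^r(\mathcal M)$ for $2\le r\le\infty$ and, on a torus, the real-analytic functions bounded on a fixed complex strip.

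Call a closed set $E\subset\mathcal X$ *thin* if there is $v\in\mathcal X\setminus\{0\}$ such that every line $H+\mathbb Rv$ contains at most one point of $E$. A property is *typical* if it holds outside a countable union of thin sets.

**Remark 1.1.** Thin sets are nowhere dense and shy. A typical property therefore holds on a set that is both residual and prevalent in the sense of [HSY].

The Hofer norm of a Hamiltonian diffeomorphism is the infimum of $\int_0^1(\max K_t-\min K_t)\,dt$ over the Hamiltonians $K$ generating it. The *displacement energy* $e(A)$ of $A\subset M$ is the infimum of the Hofer norms of those $\psi$ with $\psi(A)\cap A=\emptyset$. The set $A$ is *displaceable* if $e(A)<\infty$. We call $M$ *aspherical* if $\omega$ and $c_1$ vanish on $\pi_2(M)$.

**Theorem 1.1.** *For a typical $H\in\mathcal X$ the following hold.*

1. *If two first integrals $F,G$ are differentiable at a point $x$, then $\{F,G\}(x)=0$. In particular, the differentials of any finite family of Lipschitz first integrals have rank at most $n$ almost everywhere.*

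2. *Suppose $M$ is aspherical. Let $\Phi=(F_1,\dots,F_k)$ consist of first integrals, and let $B\subset M$ be a symplectically embedded closed ball of radius $\rho$. Then some level set $A$ of $\Phi$ meets $B$ and satisfies*
$$
e(A)\ge \frac{\pi\rho^2}{k+1}.
$$

3. *There is a non-displaceable compact invariant set $A$ on which every first integral is constant.*

*The sets $A$ in items 2 and 3 have lower box dimension at least $n$.*

Item 3 comes from a statement about orbits. An *$\eta$-chain with $m$ jumps* is a sequence of orbits $O_0,\dots,O_m$ with $\operatorname{dist}(O_j,O_{j+1})<\eta$.

**Theorem 1.2.** *For a typical $H\in\mathcal X$ the following holds. Let $U_1,\dots,U_k$ be displaceable open sets. Then for every $\eta>0$ there is an $\eta$-chain with at most $12k^3$ jumps whose union is contained in none of the $U_i$.*

The content of this theorem is that the number of jumps does not depend on $\eta$. The same method gives instability of size independent of the Hamiltonian.

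**Theorem 1.3.** *Let $F,G\in C^1(M)$ with $\{F,G\}\not\equiv0$. There is $\delta=\delta(F,G)>0$ such that the Hamiltonians having an orbit along which $F$ or $G$ changes by more than $\delta$ form an open and dense subset of $\mathcal X$.*

### 1.2. Discussion of the result

**Relation with the closing lemma.** Markus and Meyer [MM] proved that generic smooth Hamiltonians are not completely integrable. Their argument concerns smooth integrals and takes place near an elliptic equilibrium.

To obtain information on every open set, one usually appeals to periodic orbits. A continuous integral is constant on the $n$-dimensional unstable manifold of a hyperbolic periodic orbit, so density of such orbits would give the dimension bound in item 2. A smooth closing lemma holds for Hamiltonian maps of surfaces [AI]. It fails for Hamiltonian flows on certain symplectic tori [He]. These tori are aspherical, so Theorem 1.1 applies to them in full.

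**Results on nearly integrable systems.** Theorems on Arnold diffusion for a priori stable systems, such as [BKZ, CX, Gu], first fix a generic direction of perturbation and then take its size small depending on that direction. They do not give a dense subset of a whole neighborhood of the integrable Hamiltonian.

Theorem 1.3 gives such a subset near every superintegrable system, meaning one with two non-commuting integrals. The drift in that theorem is of secular type. For each fixed generic direction it is what averaging predicts. The new point is that no perturbation can suppress it robustly, whatever dynamics that perturbation creates.

**Relation with symplectic topology.** Involution of continuous functions was introduced by Cardin and Viterbo [CV]. We use a weaker notion, suited to time-dependent approximations. The use of symplectic rigidity to produce connecting orbits under $C^0$ hypotheses is due to Buhovsky, Entov and Polterovich [BEP, EP2]. These are the closest predecessors of Theorem 1.3.

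The passage from involution to a non-displaceable level set follows Entov and Polterovich [EP1] and its approximate version [EPZ]. The coloring of a cover used in item 2 appears in [Pol, Se]. Maximum inequalities for disjointly supported Hamiltonians were proved in [HLS, Ta] under hypotheses on the supports; see also [Va]. We need arbitrary supports but only non-negative Hamiltonians, and we prove that case in Section 5.

**What is not proved.** We do not prove the quasi-ergodic hypothesis, which is false in this generality, and we do not remove the jumps in Theorem 1.2. We do not know whether the bound $n$ can be lowered when $n$ is large. The constant in item 2 depends on $k$, so that item concerns finite families of integrals only.

### 1.3. Scheme of the proof

Suppose $F$ and $G$ are almost conserved by an autonomous $H$, and consider $H+\epsilon G$. In the frame moving with the flow of $H$, and in the slow time $s=\epsilon t$, the new Hamiltonian is $G\circ\phi_H^{s/\epsilon}$. Its derivatives may be arbitrarily large, but it stays uniformly close to $G$.

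If $F$ is also almost conserved by $H+\epsilon G$, then a Hamiltonian uniformly close to $G$ almost preserves $F$. Symplectic rigidity forbids this unless $F$ and $G$ almost commute. Thus, on each line parallel to $G$, at most one Hamiltonian almost conserves a given non-commuting pair. A countable dense set of pairs then takes care of all continuous functions.

In Section 2 we state the resulting inequality and deduce the theorems from it. The statements used there are proved in Sections 3–5 and in the appendix.

## 2. The involution defect

### 2.1. The key inequality

We write $\|\cdot\|$ for the uniform norm and use the convention $\iota_{X_K}\omega=-dK$. Recall that
$$
\begin{aligned}
\phi_K^t\phi_L^t\quad&\text{is generated by}\quad (K\#L)_t=K_t+L_t\circ(\phi_K^t)^{-1},\\
(\phi_L^t)^{-1}\phi_K^t\quad&\text{is generated by}\quad (K_t-L_t)\circ\phi_L^t .
\end{aligned}
\tag{2.1}
$$

**Definition 2.1.** The *involution defect* $D(F,G)$ of $F,G\in C(M)$ is the infimum of the numbers $\delta>0$ with the following property. For every $T>0$ there is a smooth $K:M\times[0,T]\to\mathbb R$ such that
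$$
\|K_t-G\|\le\delta,\qquad \|F\circ\phi_K^t-F\|\le\delta,\qquad 0\le t\le T.
\tag{2.2}
$$
We say that $F,G$ are *in involution* if $D(F,G)=D(G,F)=0$.

Smooth Poisson commuting functions are in involution. The definition gives
$$
|D(F,G)-D(F',G')|\le 2\max\{\|F-F'\|,\|G-G'\|\}.
\tag{2.3}
$$

**Theorem 2.2** (see Section 3). *For a typical $H\in\mathcal X$,*
$$
D(F,G)\le 2\max\{\Delta_H(F),\Delta_H(G)\}\qquad\text{for all }F,G\in C(M).
\tag{2.4}
$$
*In particular, any two first integrals are in involution.*

This is the only place where typicality is used. The next statement relates the defect to the Poisson bracket.

**Proposition 2.3** (see Section 4). *Suppose $F,G\in C(M)$ are differentiable at $x_0$ and $\{F,G\}(x_0)\ne0$. Then $D(F,G)>0$.*

*Proof of Theorem 1.1, item 1.* By (2.4), two first integrals have zero defect. Proposition 2.3 shows that their bracket vanishes wherever both are differentiable. The Hamiltonian vectors of a family of integrals differentiable at $x$ therefore span an isotropic subspace of $T_xM$, whose dimension is at most $n$. The claim for Lipschitz integrals follows from Rademacher's theorem. ∎

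*Proof of Theorem 1.3.* Put $\delta=D(F,G)/3$, which is positive by Proposition 2.3. The set
$$
\{H\in\mathcal X:\max\{\Delta_H(F),\Delta_H(G)\}>\delta\}
$$
is open, since solutions on bounded time intervals depend continuously on $H$. It contains every $H$ satisfying (2.4), so it is dense by Baire's theorem. ∎

### 2.2. Spectral invariants

We use the spectral invariant $c(K)$ of a smooth Hamiltonian $K:M\times[0,1]\to\mathbb R$ associated with the fundamental class. Hamiltonians are not normalized, and signs are chosen so that $c$ is increasing.

**Proposition 2.4** ([Sc, Oh]; for (S3) and (S4) see [FGS, Us]). *On every closed symplectic manifold the following hold.*

* **(S1)** *$c(0)=0$, and*
$$
\int_0^1\min(K_t-L_t)\,dt\le c(K)-c(L)\le\int_0^1\max(K_t-L_t)\,dt .
$$
* **(S2)** *$c(K\#L)\le c(K)+c(L)$.*
* **(S3)** *If $K$ has compact support in $U\times[0,1]$, then $c(K)\le e(U)$.*
* **(S4)** *If $B$ is a symplectically embedded ball of radius $\rho$ and $0<a<\pi\rho^2$, there is $K\in C^\infty(M)$, supported in $B$, with $0\le K\le a$ and $c(K)=a$.*

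By (S1), $c$ extends to $C(M)$ by continuity, and the extension satisfies (S1) and (S3).

**Lemma 2.5.** *For $F,G\in C(M)$ and $T>0$,*
$$
c(T(F+G))\le c(TF)+c(TG)+3T\,D(F,G).
$$

*Proof.* By (2.3) and (S1) we may assume that $F$ is smooth. Let $\delta>D(F,G)$, take $K$ satisfying (2.2), and put $K'_t=TK_{Tt}$ for $0\le t\le1$. By (2.1) and (2.2),
$$
\|(K'\#TF)_t-T(F+G)\|\le2T\delta .
$$
Properties (S1) and (S2) give
$$
c(T(F+G))\le c(K')+c(TF)+2T\delta\le c(TG)+c(TF)+3T\delta. \qquad ∎
$$

Consequently, if $H$ satisfies (2.4), then
$$
c(T(F+G))\le c(TF)+c(TG)+6T\max\{\Delta_H(F),\Delta_H(G)\}.
\tag{2.5}
$$

We need two more facts.

**Proposition 2.6** (see Section 5). *Let $M$ be aspherical, and let $U_1,\dots,U_m$ be pairwise disjoint open sets. If $K_i\in C(M)$ is non-negative and has compact support in $U_i$, then*
$$
c(K_1+\dots+K_m)\le\max_i c(K_i).
$$

**Lemma 2.7** (see the appendix). *A compact set $A\subset M$ with $e(A)>0$ has lower box dimension at least $n$.*

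The last assertion of Theorem 1.1 follows from items 2 and 3 by this lemma. For the rest of the section, $H$ satisfies (2.4).

### 2.3. Level sets of finitely many integrals

*Proof of Theorem 1.1, item 2.* Suppose that $e(\Phi^{-1}(y))<\pi\rho^2/(k+1)$ for every $y\in\Phi(B)$. A diffeomorphism that displaces a compact set also displaces a neighborhood of it. Moreover, every neighborhood of $\Phi^{-1}(y)$ contains the preimage of a neighborhood of $y$. By compactness, $\Phi(B)$ is therefore covered by finitely many open sets $W\subset\mathbb R^k$ satisfying
$$
e(\Phi^{-1}W)\le b,\qquad\text{where}\quad 0<b<\frac{\pi\rho^2}{k+1}.
$$

Take a triangulation of $\mathbb R^k$ and consider the open stars of the vertices of its barycentric subdivision. Let $V_\alpha$ be the finitely many stars that meet $\Phi(B)$. If the triangulation is fine enough, each $V_\alpha$ lies in one of the sets $W$.

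Give a star the color $j\in\{0,\dots,k\}$ if its center is the barycenter of a $j$-simplex. Distinct stars of one color are disjoint. Choose continuous $\chi_\alpha\ge0$ with compact support in $V_\alpha$ and with $\sum_\alpha\chi_\alpha\ge1$ on $\Phi(B)$. Put
$$
G_j=\sum_{\alpha\text{ of color }j}\chi_\alpha\circ\Phi .
$$

Proposition 2.6 and (S3) give $c(TG_j)\le b$ for all $T>0$. The $G_j$ and their sums are first integrals, so (2.5) gives
$$
c\big(T(G_0+\dots+G_k)\big)\le(k+1)b .
$$

Choose $a$ with $(k+1)b<a<\pi\rho^2$, and take $K$ from (S4). Then $K\le a(G_0+\dots+G_k)$ on $M$. By (S1), $a=c(K)\le(k+1)b$, a contradiction. ∎

### 2.4. Chains with a bounded number of jumps

*Proof of Theorem 1.2.* Let $d_i(x)$ be the least $m$ for which there is an $\eta$-chain $O_0,\dots,O_m$ with $x\in O_0$ and $O_m\not\subset U_i$. It is finite because $M$ is connected and $U_i\ne M$. The function $d_i$ is constant on orbits and vanishes outside $U_i$. It also satisfies
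$$
|d_i(x)-d_i(y)|\le1\qquad\text{if }\operatorname{dist}(x,y)<\eta .
$$

Put $L=6k^2$. It suffices to find $x$ with $d_i(x)\le L$ for all $i$. Indeed, traversing the corresponding $k$ chains out and back gives the required chain, with at most $2kL=12k^3$ jumps.

Suppose there is no such $x$, and define
$$
g_i=\frac1L\min\{(d_i-1)^+,L\}.
$$
Then $\sum_i g_i\ge1$ everywhere. Each $g_i$ is constant on orbits and vanishes at distance less than $\eta$ from $M\setminus U_i$. Its values at two points less than $\eta$ apart differ by at most $1/L$.

Let $\{\lambda_\beta\}$ be a finite continuous partition of unity, with $\lambda_\beta$ supported in the ball of radius $\eta/2$ around a point $z_\beta$. Put
$$
F_i=\sum_\beta g_i(z_\beta)\lambda_\beta .
$$
Then $F_i$ has compact support in $U_i$, and $\sum_iF_i\ge1$. We also have $\|F_i-g_i\|\le1/L$, so $\Delta_H(F_i)\le2/L$.

The sum $F_1+\dots+F_j$ has drift at most $2j/L$. Applying (2.5) successively, together with (S1) and (S3), we obtain
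$$
T\le c\Big(T\sum_iF_i\Big)\le\sum_i e(U_i)+6T\sum_{j=1}^{k-1}\frac{2j}{L}
=\sum_i e(U_i)+\frac{k-1}{k}\,T .
$$
This is false for large $T$. ∎

*Proof of Theorem 1.1, item 3.* Call two points equivalent if every first integral takes the same value at both. The equivalence classes are compact and invariant. Suppose that all of them are displaceable.

Let $A$ be a class and $U$ a displaceable open neighborhood of $A$. For each $z\notin U$ there is a first integral that vanishes on $A$ but not at $z$. By compactness, a finite sum $S$ of squares of such integrals satisfies $S\ge2\sigma$ on $M\setminus U$, for some $\sigma>0$. The first integral $(\sigma-S)^+$ is positive on $A$ and has compact support in $U$.

Using compactness again and rescaling, we get first integrals $G_1,\dots,G_k\ge0$, supported in displaceable open sets $U_1,\dots,U_k$, with $\max_iG_i\ge1$ everywhere. Choose $\eta$ so small that each $G_i$ differs by less than $1/(12k^3)$ at points less than $\eta$ apart.

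Consider any $\eta$-chain with at most $12k^3$ jumps. Some $G_i$ is at least $1$ on its first orbit, and is therefore positive on the whole chain. Hence the chain lies in $U_i$, contradicting Theorem 1.2. ∎

## 3. Perturbation along an approximate integral

In this section we prove Theorem 2.2. In the autonomous case we regard functions on $M$ as functions of $(x,t)$ that do not depend on $t$. For $u\in C(\mathcal M)$ write $u_0=u(\cdot,0)$ and
$$
\widetilde\Delta_H(u)=\sup_{x\in M,\ t\in\mathbb R}|u(\phi_H^tx,t)-u_0(x)| .
$$
This quantity is lower semicontinuous in $H\in\mathcal X$ and $2$-Lipschitz in $u$.

**Lemma 3.1.** *Let $H,u,v\in\mathcal X$ and $\epsilon>0$. Suppose*
$$
\widetilde\Delta_H(u)\le a,\qquad \widetilde\Delta_H(v)\le a,\qquad \widetilde\Delta_{H+\epsilon v}(u)\le a .
$$
*Then $D(u_0,v_0)\le2a$.*

*Proof.* Assume first that $H$ and $v$ are smooth. By (2.1) and a change of time, the Hamiltonian
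$$
K(x,s)=v\big(\phi_H^{s/\epsilon}x,\ s/\epsilon\big)
$$
has the flow
$$
\psi^s=\big(\phi_H^{s/\epsilon}\big)^{-1}\circ\phi_{H+\epsilon v}^{s/\epsilon}.
$$
The second hypothesis gives $\|K_s-v_0\|\le a$.

Put $t=s/\epsilon$. By the first hypothesis, $u_0(\psi^sx)$ is within $a$ of
$$
u\big(\phi_H^t\psi^sx,\,t\big)=u\big(\phi^t_{H+\epsilon v}x,\,t\big).
$$
By the third hypothesis, this number is within $a$ of $u_0(x)$. Hence $\|u_0\circ\psi^s-u_0\|\le2a$ for all $s$.

In general, these two estimates still hold for the $K$ and $\psi^s$ defined by the formulas above. Fix $T$, and replace $H$ and $v$ in those formulas by smooth $C^2$-approximations. The resulting Hamiltonians are smooth. They converge uniformly to $K$ on $M\times[0,T]$, and their flows converge uniformly to $\psi^s$. Thus (2.2) holds for every $\delta>2a$. ∎

**Lemma 3.2.** *For every $H\in\mathcal X$ and $F\in C(M)$ there is $u\in C(\mathcal M)$ with $u_0=F$ and $\widetilde\Delta_H(u)=\Delta_H(F)$.*

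*Proof.* In the autonomous case take $u=F$. In the periodic case define
$$
u(\phi_H^tx,t)=(1-t)F(x)+tF(\phi_H^1x),\qquad 0\le t\le1 .
$$
Then $u(\cdot,0)=u(\cdot,1)=F$, so $u$ is continuous on $M\times\mathbb T$. For $j\in\mathbb Z$ and $j\le t\le j+1$, the value $u(\phi_H^tx,t)$ is a convex combination of $F(\phi_H^jx)$ and $F(\phi_H^{j+1}x)$. The claim follows. ∎

*Proof of Theorem 2.2.* Choose a countable set $\mathcal X_0\subset\mathcal X$ that is dense in $C(\mathcal M)$. For $u,v\in\mathcal X_0$ and rational $a>0$ with $D(u_0,v_0)>2a$, define
$$
E(u,v,a)=\{H\in\mathcal X:\ \widetilde\Delta_H(u)\le a,\ \ \widetilde\Delta_H(v)\le a\}.
$$
This set is closed, and $v\ne0$ because $D(u_0,0)=0$. By Lemma 3.1 it cannot contain both $H$ and $H+\epsilon v$ with $\epsilon>0$. Hence it is thin.

Suppose $H$ violates (2.4) for some $F,G$. Choose a rational $a$ with
$$
\max\{\Delta_H(F),\Delta_H(G)\}<a<\tfrac12D(F,G).
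$$
Extend $F$ and $G$ by Lemma 3.2, and approximate the extensions uniformly by $u,v\in\mathcal X_0$. If the approximation is close enough, then $\widetilde\Delta_H(u)<a$ and $\widetilde\Delta_H(v)<a$. By (2.3) we also have $D(u_0,v_0)>2a$.

Thus $H\in E(u,v,a)$. So (2.4) holds outside a countable union of thin sets. ∎

## 4. The defect and the Poisson bracket

We use the energy-capacity inequality of Lalonde and McDuff [LM]: a symplectically embedded ball of radius $\rho$ in any symplectic manifold has displacement energy at least $\pi\rho^2/2$.

*Proof of Proposition 2.3.* Work in a Darboux chart centered at $x_0=0$. Let
$$
\ell(z)=G(0)+dG(0)z,
$$
and let $X$ be the constant Hamiltonian vector field of $\ell$. Then
$$
\kappa:=|dF(0)X|=|\{F,G\}(0)|>0 .
$$
Choose $0<\theta<1$ with $\theta|dF(0)|\le\kappa/8$.

For small $R>0$ let $B_R$ and $Q_R$ be the open balls about $0$ of radii $\theta R$ and $(|X|+1)R$. Differentiability gives $\sup_{Q_{2R}}|G-\ell|=o(R)$. Use a cutoff function to interpolate between $\ell$ and a smooth approximation of $G$. This gives $G_R\in C^\infty(M)$ with
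$$
G_R=\ell\ \text{ on }Q_R,\qquad \|G_R-G\|=o(R).
$$
In particular, $\phi_{G_R}^R(B_R)=B_R+RX$.

For $x\in B_R$ and $y\in B_R+RX$, differentiability of $F$ gives
$$
|F(y)-F(x)|\ge\kappa R-2\theta|dF(0)|R-o(R).
$$
Fix $R$ so small that the right-hand side exceeds $\kappa R/2$ and $\|G_R-G\|<\pi\theta^2R/8$. Put
$$
\delta=\min\{\kappa R/2,\ \pi\theta^2R/8\}.
$$

Suppose $D(F,G)<\delta$, and take $K$ satisfying (2.2) with $T=R$. By (2.1), the Hofer norm of $(\phi_{G_R}^R)^{-1}\phi_K^R$ is at most
$$
2R\big(\delta+\|G_R-G\|\big)<\tfrac12\pi\theta^2R^2\le e(B_R).
$$
This map therefore does not displace $B_R$. Hence some $x\in B_R$ has $\phi_K^R(x)\in B_R+RX$. Then $|F(\phi_K^Rx)-F(x)|>\delta$, contrary to (2.2). We conclude that $D(F,G)\ge\delta$. ∎

## 5. Hamiltonians with disjoint supports

In this section we prove Proposition 2.6. We first recall the definition of $c$ on an aspherical manifold (see [Sa, Sc]).

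For a non-degenerate Hamiltonian $L$ on $M\times\mathbb T$, the Floer complex $CF(L)$ is generated by the finitely many contractible $1$-periodic solutions. It is filtered by the action
$$
\mathcal A_L(x)=\int_0^1L(x(t),t)\,dt-\int_{\bar x}\omega ,
$$
where $\bar x$ is a disc spanning $x$. The differential decreases the action.

Let $CF_{\ge a}(L)$ be the quotient by the subcomplex generated by the solutions of action less than $a$. The fundamental class of $M$ determines a class $\mu_L\in HF(L)$, and continuation maps preserve these classes. Write $\mu_L^a$ for the image of $\mu_L$ in the homology of $CF_{\ge a}(L)$. Then
$$
c(L)=\inf\{a:\mu_L^a=0\}.
$$

*Proof of Proposition 2.6.* By (S1) we may assume that the $K_i$ are smooth. Put $K=\sum_iK_i$ and fix $a>\max_ic(K_i)$. Since $K_i\ge0$, we have $a>0$.

*Step 1. The generators.* The support of each $K_i$ is invariant under the flows of $K$ and $K_i$. A solution of $K$ outside all the supports is constant and has action zero. The same holds for a solution of $K_i$ outside its own support.

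Choose a smooth, $C^2$-small function $P$ on $M\times\mathbb T$ such that
$$
L=K+P,\qquad L_i=K_i+P\quad(1\le i\le m)
$$
are all non-degenerate. If $P$ is small enough, then $c(L_i)<a$. By the Arzelà–Ascoli theorem and the preceding paragraph, we may also assume the following:

* each contractible $1$-periodic solution of $L$ with action at least $a$ lies in one of the $U_i$;
* each such solution of $L_i$ lies in $U_i$.

Since $L=L_i$ on $U_i\times\mathbb T$, the generators of $CF_{\ge a}(L)$ form the disjoint union of the generators of the complexes $CF_{\ge a}(L_i)$. This identification preserves the action.

*Step 2. The continuation maps.* Let $\beta$ be a smooth non-increasing function, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. The homotopy
$$
L^s=L_i+\beta(s)(K-K_i)
$$
from $L$ to $L_i$ satisfies $\partial_sL^s\le0$, because all the $K_j$ are non-negative. For a continuation trajectory $w$ from $x$ to $y$, the energy identity reads
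$$
\mathcal A_L(x)-\mathcal A_{L_i}(y)
=\iint|\partial_sw|^2-\iint(\partial_sL^s)(w)\ \ge\ \iint|\partial_sw|^2 .
$$

Let $x$ and $y$ have action at least $a$, and suppose $\mathcal A_{L_i}(y)\ge\mathcal A_L(x)$. Then no trajectory, broken or not, joins them unless $x=y\subset U_i$. In that case the stationary trajectory is the only one. It is regular, since $x$ is non-degenerate and $L^s$ does not depend on $s$ near $x$.

By Floer compactness, these counts are unchanged by a sufficiently small regular perturbation of the continuation data. We obtain chain maps
$$
\sigma_i:CF_{\ge a}(L)\longrightarrow CF_{\ge a}(L_i)
$$
such that, modulo generators of strictly smaller action, $\sigma_i(x)=x$ if $x\subset U_i$ and $\sigma_i(x)=0$ otherwise.

*Step 3. Conclusion.* Under the identification of Step 1, the map
$$
\sigma=(\sigma_1,\dots,\sigma_m):CF_{\ge a}(L)\longrightarrow\bigoplus_iCF_{\ge a}(L_i)
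$$
is triangular with unit diagonal. It is therefore an isomorphism of complexes.

In homology it sends $\mu_L^a$ to $(\mu_{L_1}^a,\dots,\mu_{L_m}^a)$, which vanishes because $c(L_i)<a$. Hence $\mu_L^a=0$ and $c(L)\le a$. Letting $P\to0$ and then $a\downarrow\max_ic(K_i)$ completes the proof. ∎

## Appendix. Displacement energy and dimension

*Proof of Lemma 2.7.* Choose $K_1,\dots,K_p\in C^\infty(M)$ whose Hamiltonian vector fields span every tangent space. For $b\in\mathbb R^p$ let $\psi_b$ be the time-one map of $\sum_ib_iK_i$.

The map $b\mapsto\psi_b(x)$ is a submersion at $0$, uniformly in $x$. Hence there are $b_0,C>0$ such that, for all $x,y\in M$ and $\epsilon>0$,
$$
\operatorname{Leb}\{|b|\le b_0:\operatorname{dist}(\psi_b(x),y)\le\epsilon\}\le C\epsilon^{2n}.
$$
Decrease $b_0$ so that all these $\psi_b$ have Hofer norm less than $e(A)$. Then $\psi_b(A)\cap A\ne\emptyset$ for every $|b|\le b_0$.

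Suppose $A$ is covered by $N(\epsilon)$ balls of radius $\epsilon$, with centers $x_i$. The maps $\psi_b$ are uniformly Lipschitz. So for each such $b$ there are $i,j$ with $\operatorname{dist}(\psi_b(x_i),x_j)\le C'\epsilon$. Summing over the pairs $(i,j)$ gives
$$
\operatorname{Leb}\{|b|\le b_0\}\le C\,N(\epsilon)^2(C'\epsilon)^{2n}.
$$
Thus $N(\epsilon)\ge\mathrm{const}\cdot\epsilon^{-n}$. ∎
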